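\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\hlst}{\mathrm{HL}^{\ast}}

\title{Distance Labeling of Sparse Graphs Beyond Hubs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shortest exact distance labels known for graphs with $n$ vertices and $O(n)$ edges have
$O(n\log\log n/\log n)$ bits and come from a hub labeling of 2016. We give labels of
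$n/2^{\Omega((\log n)^{1/3})}$ bits. They work for directed graphs with polynomial weights
and up to $n^{3/2-\eps}$ edges, a range in which even $o(n)$ was open. The saving becomes
polynomial when shortest paths have few edges. Labels of $n^{1-\Omega(1)}$ bits give exact
distances on graphs of bounded degree and logarithmic diameter, and $(1+\eta)$-approximate
distances on all undirected graphs with $n^{3/2-\eps}$ edges. Two-hop labelings cannot match
this: we construct graphs of bounded degree and logarithmic diameter that need $n^{1-o(1)}$
entries per vertex even with Steiner hubs. Our labels simulate a parallel shortest-path
algorithm, whose messages the source stores in compressed form and the target decodes from a
small part of the graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

Short distance labels have nearly always been built from hubs. A distance labeling gives each
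vertex a string, so that the distance between two vertices can be computed from their strings
alone. General unweighted graphs need $\Theta(n)$ bits per vertex, and the classical savings
for trees, planar graphs and graphs of small treewidth come from storing distances to
separators~\cite{GPPR04}. A sparse graph need not have small separators. For sparse graphs the
lower bound is still the $\Omega(\sqrt n)$ of Gavoille, Peleg, P\'erennes, and
Raz~\cite{GPPR04}, while the upper bound is within a logarithmic factor of $n$.

In the two-hop format of Cohen, Halperin, Kaplan, and Zwick~\cite{CHKZ02}, a vertex stores a
number for each of its hubs, and a query returns the least sum over the common hubs. The hubs
are either vertices or, in the Steiner variant, arbitrary objects. Cohen et al.\ conjectured
that $O(n\sqrt m)$ entries in total suffice on $m$ edges. Kosowski, Uzna\'nski, and
Viennot~\cite{KUV19} showed that vertex hubs need $n/2^{O(\sqrt{\log n})}$ entries per vertex
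at maximum degree three. Wang~\cite{Wan26} recently determined how much Steiner hubs save on
products of betweenness-free metrics, and pointed out that the lower bound for sparse graphs
covers vertex hubs only.

The upper bounds have not moved for ten years. Alstrup, Dahlgaard, Knudsen, and
Porat~\cite{ADKP16} gave the first labels of $o(n)$ bits for sparse graphs, and Gawrychowski,
Kosowski, and Uzna\'nski~\cite{GKU16} reached $O(n\log\log n/\log n)$. Both schemes use hubs,
and both are sublinear only when $m=n^{1+o(1)}$. Kosowski et al.\ suggested that the right
answer may have the form $n/2^{(\log n)^c}$. Their hub labeling would reach that form if the
Ruzsa--Szemer\'edi problem had quasipolynomial bounds, which is a long-standing open question.
Kopelowitz, Korin, and Roditty~\cite{KKR26} survey the same state of affairs in November 2026.

\emph{Can a sparse graph be labeled with far fewer than $n/\log n$ bits per vertex, and can
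hubs of any kind keep up?} We answer yes to the first question and no to the second.

\subsection{Our Results}\label{sec:results}

Graphs are directed and have nonnegative integer weights bounded by a polynomial in $n$,
unless we say otherwise. All upper bounds are on the longest label, in bits.

\begin{theorem}[sparse graphs]\label{thm:main}
For every $\eps>0$ there is a $c>0$ such that graphs with $n$ vertices and at most
$n^{3/2-\eps}$ edges have exact distance labels of
\[
  O\Bigl(n\big/2^{\,c(\log n)^{1/3}}\Bigr)\quad\text{bits.}
\]
\end{theorem}

This is an unconditional upper bound of the form proposed in~\cite{KUV19}. To our knowledge it
is the first to save more than a logarithmic factor on sparse graphs, and the first of size
$o(n)$ on $n^{1+\Omega(1)}$ edges. It applies to reachability as a special case. It also gives
labels of the same length with additive error two for \emph{all} unweighted undirected graphs
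(Corollary~\ref{cor:additive}).

The saving depends on the number of edges on a shortest path, and it is polynomial when that
number is small.

\begin{theorem}[polynomial savings]\label{thm:poly}
Fix $\eps,\eta>0$ and $C\ge1$. There is a $c>0$ for which the following hold.
\begin{enumerate}
\item For every $\ell\ge2$, graphs with at most $n^{3/2-\eps}$ edges have labels of
$O(n^{1-c/\log^2\ell})$ bits that never underestimate a distance and are exact on every pair
joined by a shortest path of at most $\ell$ edges.
\item Graphs of maximum degree $C$, in which every reachable pair has a shortest path of at
most $C\log n$ edges, have exact labels of $O(n^{1-c})$ bits.
\item Undirected graphs with positive weights and at most $n^{3/2-\eps}$ edges have labels of
$O(n^{1-c})$ bits with stretch $1+\eta$.
\end{enumerate}
\end{theorem}

Part 2 includes all unweighted graphs of bounded degree and logarithmic diameter. On that
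class the two-hop format needs almost linear labels, whatever its hubs are. As
in~\cite{Wan26}, let $\hlst(G)$ be the least total number of entries in a two-hop labeling of
$G$ with Steiner hubs and arbitrary real values.

\begin{theorem}[Steiner hubs]\label{thm:steiner}
For infinitely many $n$ there is an unweighted undirected graph $G$ with $n$ vertices, maximum
degree five and diameter $O(\log n)$ such that
\[
  \hlst(G)\ \ge\ n^2\big/2^{O(\sqrt{\log n\log\log n})}.
\]
The same bound holds for two-hop reachability labelings with Steiner hubs, on acyclic graphs of
maximum degree four and depth $O(\log n)$.
\end{theorem}

So Steiner hubs do not rescue the $O(n\sqrt m)$ conjecture, even for reachability. Together,
Theorems~\ref{thm:poly} and~\ref{thm:steiner} show that general labels beat every two-hop
labeling by a polynomial factor in the worst case over one natural class.
Table~\ref{tab:results} collects the upper bounds. We do not obtain $n^{1-\Omega(1)}$ bits for
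exact distances on all sparse graphs, and that question remains open.

\begin{table}[t]
\centering\footnotesize
\begin{tabular}{@{}lllll@{}}
\toprule
graphs & answer & before & here & where \\
\midrule
$O(n)$ edges & exact & $O(n\log\log n/\log n)$ & $n/2^{\Omega((\log n)^{1/3})}$ &
  Theorem~\ref{thm:main} \\
$n^{3/2-\eps}$ edges & exact & $O(n)$ & $n/2^{\Omega((\log n)^{1/3})}$ &
  Theorem~\ref{thm:main} \\
bounded degree, diameter $O(\log n)$ & exact & $O(n\log\log n/\log n)$ & $n^{1-\Omega(1)}$ &
  Theorem~\ref{thm:poly} \\
all & error $+2$ & $n/(\log n)^{1-o(1)}$ & $n/2^{\Omega((\log n)^{1/3})}$ &
  Corollary~\ref{cor:additive} \\
\bottomrule
\end{tabular}
\caption{Label lengths in bits for unweighted undirected graphs. The earlier bounds are
from~\cite{GKU16}, and from~\cite{GPPR04} in the second row. The new bounds in the first two
rows also allow directions and weights.}
\label{tab:results}
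\end{table}

\subsection{Overview}\label{sec:overview}

Put a processor at every vertex, and let any two processors exchange messages. Suppose they
can compute all distances from a source $u$ in $r$ rounds, with few messages per processor,
given short advice that depends on $u$. We turn any such protocol into labels
(Theorem~\ref{thm:simulation}).

The processors are hashed onto machines named by bit strings. The label of the target $v$
holds the initial data of the machines in a Hamming ball around its own machine, which is a
polynomially small part of the graph. The label of $u$ holds the advice and a linear sketch of
all the messages. The sketch is shorter than the messages, yet it reveals what a machine
receives to anyone who knows what the \emph{nearby} machines send (Lemma~\ref{lem:shift}). The
decoder therefore simulates the protocol on a ball that shrinks a little in every round, and
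ends at the machine of $v$. With $r$ rounds the sketch saves a factor $n^{\Omega(1/r^2)}$.

It remains to find a protocol with few rounds and few messages. Repeated squaring handles
paths of $\ell$ edges in $O(\log\ell)$ rounds, but it squares the degree each time. We use the
advice to bring the degree back down after every squaring. The advice lists the true distance
$d(x)$ from $u$ for a random sample of vertices $x$. An edge of weight $w$ from $z$ to a
sampled $x$ gives the lower bound $d(z)\ge d(x)-w$, and $z$ takes the best such bound $L(z)$.
Every vertex then ranks its incoming edges by $L(z)+w$ and keeps only the first few.

The right edge survives for almost every vertex. An edge $(z,x)$ with $L(z)+w<d(x)$ is one
that would have improved $L(z)$ had $x$ been sampled, and each $z$ has few of those. So on
average few edges can outrank the right one (Lemma~\ref{lem:prune}). The advice simply
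includes the distances of the exceptional vertices.

For paths of at most $\ell$ edges the two steps save a factor $n^{\Omega(1/\log^2\ell)}$.
Random hubs save a factor of about $\ell$ on the longer paths. The savings meet when
$\log\ell$ is of order $(\log n)^{1/3}$, which gives Theorem~\ref{thm:main}.

The lower bound is independent of all this. We take the layered graph of~\cite{KUV19} and
delete half of its edges at random. A Steiner hub that serves many pairs certifies that many
edges survived. A union bound limits the number of such edges in the two outer layers, and
induction carries the limit inward.

\subsection{Related Work}\label{sec:related}

The closest works are \cite{ADKP16,GKU16,KUV19,KKR26}, discussed above. The last two also
prove lower bounds for general labels, by reduction from the Sum-Index communication problem.
Those bounds are near-linear under the conjecture that Sum-Index needs $n^{1-o(1)}$ bits. By
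the reduction of~\cite{KKR26}, part 3 of Theorem~\ref{thm:poly} implies that this conjecture
fails. We do not study Sum-Index itself.

Lemma~\ref{lem:shift} is not new. It is the argument by which Dvir and Edelman~\cite{DE19}
derive non-rigidity from the lemma of Croot, Lev, and Pach~\cite{CLP17}, and it is close to
the simultaneous protocol of Babai, G\'al, Kimmel, and Lokam~\cite{BGKL03}. The idea that side
information shortens a broadcast underlies the protocols of Pudl\'ak, R\"odl, and
Sgall~\cite{PRS97}, index coding~\cite{BBJK11}, and coded distributed
computing~\cite{LMYA18}. Our protocols run in a version of the node-capacitated
clique~\cite{AGG19}, with preprocessing and advice added.

The bounds $L(z)$ are landmark bounds, as used in the search method of Goldberg and
Harrelson~\cite{GH05}. The count of the edges that beat a random sample is of the same kind as
in~\cite{KKT95,TZ05}. Hitting long paths with random vertices is due to Ullman and
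Yannakakis~\cite{UY91}.

For reachability, the size of a Steiner labeling is the weight of a biclique cover. Iv\'an et
al.~\cite{ILNST14} showed that this weight can exceed the size of a network realizing the
relation by a power $3/2-\eps$, and left open whether the gap can be quadratic.
Theorem~\ref{thm:steiner} gives the exponent $2-o(1)$.

\section{Preliminaries}\label{sec:prelim}

We fix the three models that appear in the paper, and reduce to graphs with unique shortest
paths.

\paragraph{Notation.}
The vertex set is $V=[n]=\{1,\dots,n\}$, with $n$ sufficiently large, and $d(u,v)$ is the
distance from $u$ to $v$. Weights are at most $n^K$ for a constant $K$, on which other
constants may depend. Logarithms are binary, $\tO$ hides powers of $\log n$, $H$ is the binary
entropy, and $|z|$ is the Hamming weight of a bit string $z$. For $a\ge0$ and
$0<\theta\le\frac12$ we use the standard estimates
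\begin{equation}\label{eq:tails}
  \sum_{i\le b/2-a}\binom bi\le2^be^{-2a^2/b},
  \qquad
  \sum_{i\le\theta b}\binom bi\le2^{H(\theta)b}.
\end{equation}

\subsection{Labels and Hubs}

A \emph{distance labeling scheme} for a class of graphs assigns a string to every vertex of
every graph in the class. One decoder, which does not know the graph, must compute $d(u,v)$
from the strings of $u$ and $v$. We describe a \emph{source label} for $u$ and a \emph{target
label} for $v$. Each vertex stores both, along with $n$ and the parameters of the scheme.

To \emph{store} a set $Q\subseteq V$ is to write into every label the distances to and from all
vertices of $Q$. This costs $O(|Q|\log n)$ bits and gives the estimate
$\min_{q\in Q}d(u,q)+d(q,v)$. The estimate is never too small, and it is exact if some shortest
path meets $Q$. By random sampling, any $n^2$ subsets of $V$ of size at least $\ell$ are all met
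by some set of $O(n\log n/\ell)$ vertices.

\begin{definition}[Steiner labelings~\cite{CHKZ02,Wan26}]\label{def:hubs}
A \emph{hub} consists of sets $A,B\subseteq V$ and functions $\alpha\colon A\to\R$ and
$\beta\colon B\to\R$ with $\alpha(x)+\beta(y)\ge d(x,y)$ on $A\times B$. It \emph{covers} the
pairs where equality holds, and its size is $|A|+|B|$. The number $\hlst(G)$ is the least total
size of a family of hubs that covers all ordered pairs of distinct vertices. For reachability,
a hub is a rectangle $A\times B$ of reachable pairs, and it covers all of them.
\end{definition}

\subsection{Protocols}

\begin{definition}[protocols]\label{def:protocol}
There is one processor for each $x\in V$. It starts with its name, a private string called its
\emph{record}, and an \emph{advice} string common to all processors. In each of $r$ rounds,
every processor sends messages of $O(\log n)$ bits to other processors of its choice. At the
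end it outputs a value. A \emph{protocol} is a fixed deterministic rule that specifies these
messages and outputs in terms of what the processor has seen. A run has \emph{load} $\lambda$
if no processor sends or receives more than $\lambda$ messages in one round.
\end{definition}

The rule will not depend on the graph. The records will depend on the graph, and the advice on
the graph and the source. Local computation is free.

\subsection{Unique Shortest Paths}

Call a graph \emph{normal} if it is strongly connected, has positive weights, has no loops or
parallel edges, and has exactly one shortest path for every ordered pair.

\begin{lemma}\label{lem:normal}
Let $G$ have in- and out-degrees at most $D$. There is a normal graph $G'$ on $V$, with
polynomial weights and degrees at most $D+1$, and a nondecreasing function $\psi$ depending
only on $n$ and $K$, such that $d_G=\psi\circ d_{G'}$. If a pair has a shortest path of at most
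$\ell$ edges in $G$, then it has one in $G'$.
\end{lemma}

\begin{proof}
Delete loops, add a directed cycle through all vertices with edge weights $W=n^{K+1}$, and keep
only the lightest of any parallel edges. Finite distances are unchanged and are less than $W$.
The other distances become at least $W$.

Replace each weight $w(e)$ by $n^7w(e)+n^6+\xi_e$, with independent uniform $\xi_e\in[n^5]$. A
path has fewer than $n$ edges. So the new lengths compare paths first by old length, then by
number of edges, and last by the sum of the $\xi_e$. The isolation lemma~\cite{MVV87} says that
a nonempty family of subsets of an $m$-set, under independent uniform weights from $[N]$, has a
unique lightest member with probability at least $1-m/N$. Hence a given pair has two shortest
paths with probability at most $n^{-3}$, and some choice of the $\xi_e$ works for all pairs.
Let $\psi(\tau)=\lfloor\tau/n^7\rfloor$ if this is less than $W$, and $\psi(\tau)=\infty$
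otherwise.
\end{proof}

\section{From Protocols to Labels}\label{sec:simulation}

This section shows that two short labels can reproduce one output of a protocol with few
rounds and small load. The graph plays no role here.

\subsection{One Shift}

Suppose each point $y$ of a cube holds a bit $f(y)$ and wants the bit at $y+h$, which may be far
away. A short common message suffices, provided that $y$ knows the bits near it. We include the
proof, which follows~\cite{CLP17,DE19}.

\begin{lemma}\label{lem:shift}
Let $0\le t<b$ be integers and let $h\in\F_2^b$. There is a map $\Sigma_h$ from functions
$f\colon\F_2^b\to\F_2$ to strings of at most $2^{b+1}e^{-(t+1)^2/(2b)}$ bits with the following
property. For every $f$ and $y$, the bit $f(y+h)$ is determined by $y$, by $\Sigma_hf$, and by
the bits $f(y+z)$ with $|z|\le t$.
\end{lemma}

\begin{proof}
If $|h|\le t$, no message is needed. Otherwise put $g=b-t-1$, and let $Z(z)$ be the set of zero
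coordinates of $z$. Then $|z|>t$ exactly when $|Z(z)|\le g$. Define
\[
  \phi(z)=\sum_{T\supseteq Z(h),\ |T|\le g}\ \prod_{i\in T}(1+z_i)
\]
over $\F_2$. For $|z|>t$, the value $\phi(z)$ is the parity of the number of sets $T$ with
$Z(h)\subseteq T\subseteq Z(z)$. That number is odd only for $z=h$. So the matrix
$\Phi_{y,y'}=\phi(y+y')$ satisfies
\[
  (\Phi f)(y)=f(y+h)+\sum_{|z|\le t}\phi(z)f(y+z),
\]
and it is enough to describe $\Phi f$.

The polynomial $\phi(y+y')$ is multilinear of degree at most $g$. Each of its monomials has
degree at most $g/2$ in $y$ or in $y'$. Grouping the monomials by that low-degree part gives
$\operatorname{rank}\Phi\le2\sum_{i\le g/2}\binom bi$, which \eqref{eq:tails} bounds as stated.
Let $\Sigma_hf$ list the coordinates of $\Phi f$ in a fixed basis of the column space of
$\Phi$.
\end{proof}

\subsection{The Simulation}

\begin{theorem}\label{thm:simulation}
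For every $0<\eps<1$ there is a $c_1\in(0,1)$ with the following property. Fix a protocol with
$r\le n$ rounds. Suppose the records have $\tO(n^{1-\eps})$ bits each. Suppose also that every
$u\in V$ has an advice string of at most $a$ bits whose run, on these records, has load
$\lambda\le n$. Then there are labels of
\[
  a+\tO\bigl(r\lambda\,n^{1-c_1/r^2}+n^{1-\eps/2}\bigr)\quad\text{bits}
\]
such that the labels of $u$ and $v$ determine the output of $v$ in the run with the advice of
$u$. The decoder depends only on the protocol and the parameters.
\end{theorem}

\begin{proof}
We hash the processors onto a product of cubes and route the messages one cube at a time. Each
routing step is then a collection of shifts, and Lemma~\ref{lem:shift} compresses them all.

\emph{Machines.} Choose an integer $k\ge1$ and $\theta\in(0,\frac12)$, depending only on
$\eps$, with $(1-H(\theta))\,k/(k+1)\ge1-\eps/2$. Put
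\[
  b=\Bigl\lfloor\frac{\log n}{k+1}\Bigr\rfloor,\qquad
  t=\Bigl\lfloor\frac{\theta b}{r}\Bigr\rfloor,\qquad
  \sigma=\lceil\log n\rceil ,
\]
so that $n/2^{k+1}\le2^{b(k+1)}\le n$. The \emph{machines} are the elements
$y=(y_1,\dots,y_k)$ of $M=(\F_2^b)^k$. For $h\in\F_2^b$, write $y+he_j$ for the machine obtained
by adding $h$ to block $j$.

Processor $x$ is hosted by the machine $\chi(x)$, where the values $\chi(x)$ are uniform and
$2\sigma$-wise independent. A random polynomial of degree less than $2\sigma$ over
$\F_{2^\sigma}$, with its values cut to $bk$ bits, is such a function. It has a seed of
$O(\log^2n)$ bits. The runs do not depend on $\chi$.

Each round is carried out in $k$ \emph{steps}. A message travels with the names of its sender
and receiver. If these are hosted by $y$ and $z$, then after step $j$ the message is at the
machine $(z_1,\dots,z_j,y_{j+1},\dots,y_k)$. The messages that move from a machine $y$ to
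$y+he_j$ in a given step $j$ form a \emph{bundle} with \emph{shift} $h$.

\emph{Balance.} We claim that for some $\chi$, every machine hosts at most
$\sigma\lceil n/|M|\rceil$ processors, and every bundle of all $n$ runs has at most
$4\lambda\sigma$ messages.

The messages of one round form a loopless multigraph of maximum degree at most $2\lambda$, so
they split greedily into $4\lambda$ matchings. A message belongs to a given bundle of step $j$
exactly when the $k+1$ blocks $z_1,\dots,z_j,y_j,\dots,y_k$ take prescribed values. This has
probability at most $2^{k+1}/n$, and these events are $\sigma$-wise independent within a
matching. So a matching puts $\sigma$ or more messages into the bundle with probability at most
\[
  \binom n\sigma\Bigl(\frac{2^{k+1}}n\Bigr)^{\sigma}
  \le\Bigl(\frac{e\,2^{k+1}}{\sigma}\Bigr)^{\sigma}=n^{-\omega(1)} .
\]
For the hosts, split $V$ into $\lceil n/|M|\rceil$ groups of size at most $|M|$. A group puts
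$\sigma$ or more processors on a given machine with probability at most $(e/\sigma)^\sigma$.
There are $n^{O(1)}$ events in all, and the claim follows. Fix such a $\chi$, and encode every
bundle as a string of one common length $B=O(\lambda\log^2n)$.

\emph{The source label.} A \emph{line} in direction $j$ is a set of $2^b$ machines that agree
outside block $j$. We identify it with $\F_2^b$. Fix a round, a step $j$, a line in direction
$j$, a shift $h$, and a position $p\in[B]$. For $y$ on the line, let $f(y)$ be bit $p$ of the
bundle that $y$ sends with shift $h$, in the run with the advice of $u$.

The label of $u$ holds the seed, the advice, and $\Sigma_hf$ for all these choices. Since
$t+1>\theta b/r$, the strings $\Sigma_hf$ have total length at most
\[
  r\cdot k\cdot2^{b(k-1)}\cdot2^b\cdot B\cdot2^{b+1}e^{-(t+1)^2/(2b)}
  \ \le\ 2rkBn\,e^{-\theta^2b/(2r^2)}
  \ =\ \tO\bigl(r\lambda\,n^{1-c_1/r^2}\bigr),
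\]
where $c_1=\theta^2/(2k+2)$.

\emph{The target label.} For radii $t_1,\dots,t_k$, let $N(t_1,\dots,t_k)$ be the set of
machines $y$ with $|y_j+\chi(v)_j|\le t_j$ for every $j$. The label of $v$ holds its name, and
the names and records of all processors hosted in $N(rt,\dots,rt)$. Since $rt\le\theta b$,
\eqref{eq:tails} bounds the number of these processors by
\[
  2^{H(\theta)bk}\cdot\sigma\lceil n/2^{bk}\rceil
  =\tO\bigl(n^{1-(1-H(\theta))k/(k+1)}\bigr)=\tO(n^{\eps/2}).
\]
So the label has $\tO(n^{1-\eps/2})$ bits.

\emph{Decoding.} The \emph{state} of a machine consists of everything its processors have seen,
together with the messages it holds in transit. The state and the seed determine all bundles
that the machine sends in the next step. The two labels give the initial states on
$N(rt,\dots,rt)$.

Suppose the decoder knows the states on $N(t_1,\dots,t_k)$ before step $j$ of some round, with
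$t_j\ge t$. Let $y$ lie in the smaller set in which $t_j$ is replaced by $t_j-t$. In this step
$y$ receives, for each $h$, the bundle that $y+he_j$ sends with shift $h$. Each bit of that
bundle has the form $f(y_j+h)$, for a function $f$ whose string $\Sigma_hf$ is in the source
label. The decoder knows the state of $y+ze_j$ whenever $|z|\le t$, and hence knows $f(y_j+z)$.
By Lemma~\ref{lem:shift} it recovers the bundle. So it knows the state of $y$ after the step.

Every round therefore lowers each radius by $t$. After $r$ rounds the decoder knows the state
of $\chi(v)$, and with it the output of $v$.
\end{proof}

\section{Pruned Doubling}\label{sec:doubling}

We now give the protocol. It doubles the reach of the edges in every phase, and it uses the
advice to keep the degrees bounded by a power of a parameter $s$.

\begin{theorem}\label{thm:protocol}
Let $I\ge1$ and $s$ be integers with $2^I\le s\le n$. There is a protocol with at most $4(I+1)$
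rounds that does the following on every normal graph with in- and out-degrees at most $D$. The
records have $O(D^2\log n)$ bits. Every source $u$ has advice of $O((I+1)(n/s)\log n)$ bits
whose run has load $s^8$. In that run every vertex $x$ outputs a value $U(x)\ge d(u,x)$, with
equality if the shortest path from $u$ to $x$ has at most $2^I$ edges.
\end{theorem}

Fix the graph and the source $u$, and write $d(x)=d(u,x)$. The shortest paths from $u$ form a
tree. Depths and ancestors refer to this tree and count edges.

A \emph{link of order $i$} is a triple $(z,x,w)$ with $z\ne x$, where $w$ is the length of some
walk from $z$ to $x$ with at most $2^i$ edges. Its \emph{tail} is $z$ and its \emph{head} is
$x$. Every link satisfies $d(z)+w\ge d(x)$, and it is \emph{tight} if equality holds. A
\emph{system} is a set of links of one order with at most one link for each ordered pair.

\subsection{Pruning}

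Let $E$ be a system and let $S\subseteq V$. For each vertex $z$ put
\begin{equation}\label{eq:L}
  L(z)=\max\{\,d(x)-w\ :\ (z,x,w)\in E,\ x\in S\,\},
\end{equation}
with $L(z)=-\infty$ if the set is empty. Then $L(z)\le d(z)$. Every vertex $x$ orders its
incoming links $(z,x,w)$ by increasing $L(z)+w$, breaking ties by the name of $z$. It
\emph{selects} the first $s^3$ of them, or all if there are fewer. Making this selection does
not require knowing $d(x)$.

\begin{lemma}\label{lem:prune}
Let $E$ be a system of order $i$, where $2^i\le s\le n$. There are sets
$S\subseteq R\subseteq V$, with $u\in R$ and $|R|\le11n/s$, such that
\begin{enumerate}
\item every vertex outside $R$ is the tail of at most $s^4$ selected links;
\item every tight link of $E$ with both ends outside $R$ is selected.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a link $(z,x,w)$ \emph{promising} if $L(z)+w<d(x)$. We bound the number of promising links
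at their tails, and use the bound at their heads.

Put each vertex into $S$ independently with probability $1/s^2$. Fix $z$ and list its outgoing
links by nonincreasing $d(x)-w$. Their heads are distinct. A link is promising exactly when
$d(x)-w>L(z)$, so every promising link comes before the first link whose head is in $S$. The
expected number of links before that one is at most $s^2$. By Markov's inequality we can fix a
set $S$ with $|S|\le3n/s^2$ for which at most $3ns^2$ links are promising.

Let $R$ consist of $u$, the vertices of $S$, and the vertices of the following three kinds.
\begin{itemize}
\item \emph{Vertices $z$ with $L(z)=d(z)$.} Such a $z$ has a tight link to some $x\in S$. The
shortest path to $z$, followed by the walk of that link, is a shortest walk to $x$. Since the
graph is normal, it is the tree path to $x$. So $z$ is one of the $2^i$ nearest ancestors of
$x$, and there are at most $s|S|\le3n/s$ such vertices.
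\item \emph{Heads of more than $s^3$ promising links.} There are at most $3n/s$.
\item \emph{Tails of more than $s^4$ selected links.} At most $ns^3$ links are selected, so there
are at most $n/s$.
\end{itemize}
Thus $|R|\le11n/s$, and the first property holds.

For the second, let $(z,x,w)$ be tight with $z,x\notin R$. Then $L(z)<d(z)$, so the link is
promising. In the order used by $x$, the promising links come before all others. There are at
most $s^3$ of them, so $x$ selects them all.
\end{proof}

\subsection{The Protocol}

\begin{proof}[Proof of Theorem~\ref{thm:protocol}]
The protocol alternates pruning and squaring. Throughout, every vertex either has its correct
distance or holds a link to the right ancestor.

Each vertex keeps an estimate $U(x)$, which starts at $0$ for $u$ and at $\infty$ elsewhere.
Phase $i$, for $i=0,\dots,I$, starts from a system $E_i$ of order $i$ in which every vertex
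knows its incoming links. The system $E_0$ consists of the edges. The advice holds the name of
$u$. For each phase it also holds the sets $S_i\subseteq R_i$ that Lemma~\ref{lem:prune} gives
for $E_i$, and the value $d(x)$ for every $x\in R_i$. The system $E_i$ depends only on the
advice for earlier phases, so this is well defined, and the advice has the stated length.

Phase $i$ has four rounds.
\begin{enumerate}
\item Every vertex sends each of its incoming links to the tail of that link. Every $z$ can now
compute $L(z)$ from \eqref{eq:L} and the advice.
\item Every $z$ sends $L(z)$ to the heads of its links, and every $x$ makes its selection. Let
$F_i$ be the set of selected links whose tail is outside $R_i$. If $x\in R_i$, it sets
$U(x)=d(x)$. For each link $(z,x,w)\in E_i$ with $z\in R_i$, it replaces $U(x)$ by
$\min\{U(x),d(z)+w\}$.
\item Every $x$ sends a request to the tail of each of its links in $F_i$.
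\item Every $y$ answers each request with $U(y)$ and its own incoming links in $F_i$. For each
$(y,x,w)\in F_i$, the vertex $x$ replaces $U(x)$ by $\min\{U(x),U(y)+w\}$. It also forms the
link $(z,x,w'+w)$ for each $(z,y,w')\in F_i$ with $z\ne x$. The lightest such link for each pair
$(z,x)$ goes into $E_{i+1}$.
\end{enumerate}
The last phase stops after round 2. In phase 0 the messages of rounds 1 and 2 are not sent.
Instead, the record of $x$ lists its incoming edges and all outgoing edges of its in-neighbors.
From these $O(D^2\log n)$ bits and the advice, $x$ computes the values $L(z)$ it needs.

\emph{Load.} In $F_i$ the in-degrees are at most $s^3$, and the out-degrees are at most $s^4$ by
Lemma~\ref{lem:prune}. So $E_{i+1}$ has in-degrees at most $s^6$ and out-degrees at most $s^8$.
Rounds 1 and 2 send one message per link of $E_i$, for $i\ge1$. Round 3 sends one message per
link of $F_i$, and round 4 at most $s^3+1$. Since $s\ge2$, the load is at most $s^8$.

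\emph{Correctness.} Every update preserves $U(x)\ge d(x)$. Call $x$ \emph{settled} once
$U(x)=d(x)$. If $x$ has depth at least $2^i$, its \emph{true link} of order $i$ is
$(z,x,d(x)-d(z))$, where $z$ is the ancestor $2^i$ edges above $x$. We prove two statements by
induction on $i$.
\begin{itemize}
\item[(a)] At the start of phase $i$, every unsettled vertex has depth at least $2^i$, and its
true link of order $i$ is in $E_i$.
\item[(b)] After round 2 of phase $i$, every unsettled vertex has depth greater than $2^i$, and
its true link of order $i$ is in $F_i$.
\end{itemize}

Statement (a) holds for $i=0$, because $u$ is settled and the true links of order 0 are the tree
edges.

Assume (a), and let $x$ be unsettled after round 2, with true link $(z,x,w)\in E_i$. This link
is tight. If $x$ or $z$ were in $R_i$, round 2 would have settled $x$. So the link is selected,
by Lemma~\ref{lem:prune}, and it lies in $F_i$. Since $u\in R_i$ we have $z\ne u$, so the depth
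of $x$ exceeds $2^i$. This proves (b).

Assume (b), and let $x$ be unsettled after round 4, with true link $(y,x,w)\in F_i$. Then $y$
was unsettled after round 2, since otherwise its answer would have settled $x$. So the true link
of $y$ is in $F_i$ too. The two links combine into the true link of $x$ of order $i+1$. Its
weight is the distance between its ends, so it is the lightest link for that pair and lies in
$E_{i+1}$. This proves (a) for $i+1$.

Statement (b) for $i=I$ says that every vertex of depth at most $2^I$ ends up settled.
\end{proof}

\section{The Labels}\label{sec:labels}

All our upper bounds follow from one combination of Theorems~\ref{thm:simulation}
and~\ref{thm:protocol}, which we state first.

\subsection{Exact Distances}

\begin{lemma}\label{lem:hops}
For every $\eps>0$ there is a $c_0>0$ with the following property. Let $\ell\ge2$ satisfy
$\log^3\ell\le c_0\log n$. Then graphs with at most $n^{3/2-\eps}$ edges have labels of
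$\tO(n^{1-c_0/\log^2\ell})$ bits that never underestimate a distance and are exact on every pair
joined by a shortest path of at most $\ell$ edges.
\end{lemma}

\begin{proof}
Assume $\eps<\frac12$. At most $2n^{1-\eps/2}$ vertices are incident with more than
$n^{(1-\eps)/2}$ edges. Store these vertices and delete their edges. A shortest path either meets
a stored vertex or survives the deletion, and no distance decreases. It is therefore enough to
label the remaining graph and return the smaller of the two estimates. By
Lemma~\ref{lem:normal} we may take that graph to be normal, with degrees at most
$D=n^{(1-\eps)/2}+1$. The function $\psi$ is nondecreasing, so applying it to an overestimate
gives no underestimate.

Let $c_1$ be the constant of Theorem~\ref{thm:simulation}, and put
\[
  c_0=\min\Bigl\{\frac{c_1}{2592},\frac\eps2\Bigr\},\qquad
  I=\lceil\log\ell\rceil,\qquad r=4(I+1),\qquad s=\bigl\lceil n^{c_1/(9r^2)}\bigr\rceil .
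\]
Then $r\le12\log\ell$, so
\[
  \log s\ \ge\ \frac{c_1\log n}{9r^2}\ \ge\ \frac{2c_0\log n}{\log^2\ell}\ \ge\ 2\log\ell\ \ge\ I ,
\]
and Theorem~\ref{thm:protocol} applies. Its records have $\tO(n^{1-\eps})$ bits, its advice has
$\tO(n/s)$ bits, and its load is $s^8=O(n^{8c_1/(9r^2)})$, which is at most $n$.
Theorem~\ref{thm:simulation} now gives labels of
$\tO(n^{1-c_1/(9r^2)}+n^{1-\eps/2})$ bits, which is within the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\ell=2^{\lfloor(c_0\log n)^{1/3}\rfloor}$. Then $c_0\log n/\log^2\ell\ge\log\ell$, so the
labels of Lemma~\ref{lem:hops} have $\tO(n/\ell)$ bits. For each reachable pair that has no
shortest path of at most $\ell$ edges, fix one shortest path. Store a set of $O(n\log n/\ell)$
vertices that meets all these paths. Neither estimate is ever too small, and on every pair one of
them is exact. The total length is $\tO(n/\ell)$, and any constant $c<c_0^{1/3}$ absorbs the
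logarithmic factors.
\end{proof}

\subsection{Polynomial Savings and Approximation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For part 1, suppose first that $\log^3\ell\le c_0\log n$. The saving in Lemma~\ref{lem:hops} is
then at least $2^{(c_0\log n)^{1/3}}$, so halving $c_0$ absorbs the logarithmic factors.
Otherwise $\log n/\log^2\ell=O((\log n)^{1/3})$, and Theorem~\ref{thm:main} already gives the
bound.

For part 2, put $j=\lfloor\log n/(4\log(C+1))\rfloor$. Whenever $x$ can be reached from $z$ by at
most $j$ edges, add an edge from $z$ to $x$ of weight $d(z,x)$. A vertex reaches at most
$(C+1)^j\le n^{1/4}$ vertices in this way, so the new graph has $O(n^{5/4})$ edges. Distances are
unchanged, and every reachable pair has a shortest path of at most $\lceil C\log n/j\rceil=O(1)$
edges. Apply part 1 with a constant $\ell$.

For part 3 we use the hopsets of Elkin and Neiman~\cite{EN19}, in the following form (see
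also~\cite{HP19}). For every $\eta>0$ there is a constant $\ell$ such that every undirected graph
with positive weights has a set of $O(n^{5/4})$ additional edges, each weighted by the distance
between its ends, with this property: in the enlarged graph, every connected pair $u,v$ is joined
by a path of at most $\ell$ edges and length at most $(1+\eta)d(u,v)$.

Form a directed graph on $V\times\{0,\dots,\ell\}$. For each edge $xy$ of the enlarged graph, in
both directions, join $(x,i)$ to $(y,i+1)$ with the same weight. Also join $(x,i)$ to $(x,i+1)$
with weight zero. This graph has $O(n)$ vertices and $O(n^{3/2-\eps}+n^{5/4})$ edges, and its
paths have at most $\ell$ edges. So part 1 labels it exactly. The distance from $(u,0)$ to
$(v,\ell)$ lies between $d(u,v)$ and $(1+\eta)d(u,v)$. Give each vertex the labels of its first
and last copies.
\end{proof}

Theorem~\ref{thm:main} also reaches dense graphs, through the usual domination
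argument~\cite{ACIM99}.

\begin{corollary}\label{cor:additive}
All unweighted undirected graphs have labels of $n/2^{\Omega((\log n)^{1/3})}$ bits that give an
estimate between $d(u,v)$ and $d(u,v)+2$.
\end{corollary}

\begin{proof}
Store a set of $O(n^{3/4}\log n)$ vertices that contains a neighbor of every vertex of degree at
least $n^{1/4}$. If a shortest path passes through such a vertex, the stored set gives an error of
at most two. Otherwise the path survives when all edges at these vertices are deleted. The
remaining graph has $O(n^{5/4})$ edges, and Theorem~\ref{thm:main} labels it exactly. Return the
smaller estimate.
\end{proof}

\section{Steiner Hubs on Sparse Graphs}\label{sec:steiner}

We prove Theorem~\ref{thm:steiner}. The starting point is the layered graph of~\cite{KUV19}. We
delete its edges at random, show that no rectangle is dense in surviving paths, and then remove
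the weights and reduce the degree.

\subsection{Intact Rectangles}

Let $k\ge2$ and $q=2^p\ge4$. Take layers $0,\dots,2k$, each a copy of $\{0,\dots,q-1\}^k$. For
$1\le j\le k$, there are edges from layer $j-1$ to layer $j$, and from layer $2k-j$ to layer
$2k-j+1$. In both places they join the vectors that agree outside coordinate $j$. The
\emph{cost} of an edge is the square of the change in that coordinate.

Let $x$ lie in layer $j$ and $y$ in layer $2k-j$, where $0\le j\le k$, and suppose they agree in
their first $j$ coordinates. A path from $x$ to $y$ is determined by its vertex $z$ in layer $k$,
and its cost is
\[
  \|x-z\|^2+\|z-y\|^2=\tfrac12\|x-y\|^2+2\bigl\|z-\tfrac12(x+y)\bigr\|^2 .
\]
If moreover $x\equiv y\pmod2$ and $\frac12\|x-y\|^2=\tau$, call $(x,y)$ a \emph{$\tau$-pair of
level $j$}. Here $\tau$ is an integer with $0\le\tau<kq^2$. Such a pair has exactly one path of
cost $\tau$, the one through $z=\frac12(x+y)$, which we call its \emph{straight path}.

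For sets $A$ in layer $j$ and $B$ in layer $2k-j$, let $P_\tau(A,B)$ be the set of $\tau$-pairs in
$A\times B$. For $j<k$, let $\partial_\tau(A,B)$ be the set of first and last edges of their
straight paths. After some edges have been deleted, we call $(A,B)$ \emph{$\tau$-intact} if all
these straight paths survive. Put $\mu=8kp$.

\begin{lemma}\label{lem:delete}
One can delete edges so that
\begin{enumerate}
\item for some $\tau$, at least $q^{2k}/(2kq^28^k)$ of the $\tau$-pairs of level 0 keep their
straight paths;
\item for every $\tau$ and every level $j<k$, each $\tau$-intact $(A,B)$ satisfies
$|\partial_\tau(A,B)|\le\mu(|A|+|B|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Delete each edge independently with probability $\frac12$. Level 0 has $q^{2k}2^{-k}$ pairs with
$x\equiv y\pmod 2$, and each straight path survives with probability $4^{-k}$. The expected
fraction of survivors is thus $4^{-k}$. So with probability at least $4^{-k}/2$, that fraction is
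at least $4^{-k}/2$. In that case one of the $kq^2$ values of $\tau$ satisfies the first
property.

The set $\partial_\tau(A,B)$ does not depend on the deletions, and all its edges survive if
$(A,B)$ is $\tau$-intact. On each level there are at most $(2q^k)^a$ choices of $(A,B)$ with
$|A|+|B|=a$. Since $2^{-\mu}=q^{-8k}$, the second property fails with probability at most
\[
  k\cdot kq^2\sum_{a\ge1}(2q^k)^a\,2^{-\mu a}\ \le\ 4k^2q^{2-7k}\ <\ 4^{-k}/2 . \qedhere
\]
\end{proof}

Fix such a deletion. The limit on the outer edges now bounds the number of pairs.

\begin{lemma}\label{lem:intact}
For every $\tau$, each $\tau$-intact $(A,B)$ of level $j$ satisfies
$|P_\tau(A,B)|\le\mu^{k-j}(|A|+|B|)$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. At level $k$ every pair has $x=y$, so the bound holds.

Let $j<k$, and group the pairs of $P_\tau(A,B)$ by $(a,a')=(x_{j+1},y_{j+1})$. Let $A_{aa'}$ and
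$B_{aa'}$ be the sets of vectors $x$ and $y$ that occur in the group $(a,a')$. The first edge of a
straight path changes coordinate $j+1$ of $x$ from $a$ to $(a+a')/2$. So this edge determines the
triple $(x,a,a')$ and is determined by it. The last edge corresponds in the same way to
$(y,a,a')$. Hence
\begin{equation}\label{eq:boundary}
  \sum_{a,a'}\bigl(|A_{aa'}|+|B_{aa'}|\bigr)=|\partial_\tau(A,B)|\le\mu(|A|+|B|).
\end{equation}

Fix a nonempty group. Replace coordinate $j+1$ by $(a+a')/2$ in all vectors of $A_{aa'}$ and
$B_{aa'}$. This maps them bijectively onto sets $A'$ in layer $j+1$ and $B'$ in layer $2k-j-1$. Put
$\tau'=\tau-(a-a')^2/2$. A pair in $A_{aa'}\times B_{aa'}$ is a $\tau$-pair exactly when its image
is a $\tau'$-pair of level $j+1$. In that case the straight path of the image is part of the
straight path of the pair. So $(A',B')$ is $\tau'$-intact, and by induction the group has at most
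$\mu^{k-j-1}(|A_{aa'}|+|B_{aa'}|)$ pairs. Sum over the groups and use \eqref{eq:boundary}.
\end{proof}

\subsection{The Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
We first turn cost into reachability, and then reachability into distance.

\emph{Reachability.} Take $\tau$ from the first part of Lemma~\ref{lem:delete}. Replace each vertex
$x$ by copies $(x,i)$ for $0\le i\le\tau$. For each surviving edge from $x$ to $x'$ of cost $w$,
join $(x,i)$ to $(x',i+w)$ whenever $i+w\le\tau$. The \emph{sources} are the copies $(x,0)$ in layer
0, and the \emph{sinks} are the copies $(y,\tau)$ in layer $2k$. A source reaches a sink exactly
when a path of cost $\tau$ from $x$ to $y$ survives.

In- and out-degrees are at most $q$. Make every vertex the root of an outgoing and an incoming
complete binary tree of depth $p$, omitting the incoming trees in layer 0 and the outgoing trees in
layer $2k$. Let each edge join a leaf of its tail's outgoing tree to a leaf of its head's incoming
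tree, using every leaf at most once. The result is an acyclic graph $\Gamma$ of maximum degree four,
with $O(k^2q^{k+3})$ vertices. It is layered, every edge joins consecutive layers, and the sinks lie
$T=2k(2p+1)$ layers after the sources.

Let $A\times B$ be a rectangle of reachable source--sink pairs. A $\tau$-pair has only one path of
cost $\tau$, so $(A,B)$ is $\tau$-intact. By Lemma~\ref{lem:intact}, the rectangle contains at most
$\mu^k(|A|+|B|)$ of the pairs counted in Lemma~\ref{lem:delete}. All those pairs are reachable. So
every cover of the reachable source--sink pairs by such rectangles has total size at least
\begin{equation}\label{eq:lower}
  \frac{q^{2k}}{2kq^2(8\mu)^k}.
\end{equation}
Restricting the hubs of a reachability labeling of $\Gamma$ to sources and sinks gives such a cover.

\emph{Distances.} Forget the directions in $\Gamma$. Attach a new path of $T$ edges to every vertex,
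and join the far ends of these paths by a balanced binary tree. Call the resulting unweighted graph
$G$, and let $n$ be its number of vertices. It has maximum degree five and diameter $O(T+\log n)$. A
path between two vertices of $\Gamma$ that uses the new part has length at least $2T$. So a source
and a sink are at distance at least $T$, with equality exactly when the pair is reachable in
$\Gamma$.

Consider a hub $(A,B,\alpha,\beta)$ of $G$. For each integer $i$, let $A_i$ be the set of sources in
$A$ with $\lfloor\alpha\rfloor=i$, and let $B_i$ be the set of sinks in $B$ with
$\lceil\beta\rceil=T-i$. On $A_i\times B_i$ we have $d(x,y)\le\alpha(x)+\beta(y)<T+1$, so all these
pairs are reachable. If the hub covers a reachable pair, then $\alpha(x)+\beta(y)=T$, so the pair lies
in one of the rectangles $A_i\times B_i$. The rectangles have total size at most $|A|+|B|$. Hence
$\hlst(G)$ is at least \eqref{eq:lower}.

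\emph{Parameters.} Take $p=\lceil k\log k\rceil$ and let $k\to\infty$. Both $\Gamma$ and $G$ have
$q^k2^{O(k\log k)}$ vertices, and at least $q^k$. The bound \eqref{eq:lower} is
$q^{2k}2^{-O(k\log k)}$. Finally $\log n=\Theta(k^2\log k)$, so $T=O(\log n)$ and
$k\log k=O(\sqrt{\log n\log\log n})$.
\end{proof}

On graphs of bounded degree and logarithmic diameter, the best two-hop labelings therefore need
$n^{1-o(1)}$ entries per vertex in the worst case, while general labels need only $n^{1-\Omega(1)}$
bits. What keeps Theorem~\ref{thm:main} from a polynomial saving on all sparse graphs is the number
of rounds, which grows as the logarithm of the number of edges on a path. By
Theorem~\ref{thm:simulation}, such a saving would follow from a protocol with a constant number of
rounds, records and advice of $n^{1-\Omega(1)}$ bits, and load a sufficiently small power of $n$.

\end{document}
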